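# Local equations for Springer fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Springer fibers are locally set-theoretic complete intersections, for every reductive group and in every characteristic. Hence they are locally connected in codimension one and satisfy the Lefschetz hyperplane theorem. The argument assumes nothing about the orbits, so it also proves the finiteness of the number of nilpotent orbits in bad characteristic without case-by-case analysis.

## 1. Introduction

*1.1.* Let $G$ be a connected reductive group over an algebraically closed field $k$ of any characteristic. Fix a Borel subgroup $B=TU$, with maximal torus $T$ and unipotent radical $U$. Let $\Phi\supset\Phi^+$ be the roots and the positive roots, and let $W$ be the Weyl group. The flag variety $\mathcal B=G/B$ has dimension $N=\#\Phi^+$.

We consider a $G$-variety $M$, with a subvariety $M^+$ and a base point $o$, of one of two kinds.

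(i) $M=G$ with the conjugation action, $M^+=U$ and $o=1$.

(ii) $M$ is a finite-dimensional rational $G$-module whose nonzero weights, listed with multiplicity, are $c_\alpha\alpha$ for $\alpha\in\Phi$, where the $c_\alpha$ are positive rational numbers. Then $M^+$ is the sum of the weight spaces attached to $\Phi^+$, and $o=0$.

Case (ii) includes the Lie algebra $\mathfrak g$, its dual $\mathfrak g^*$, and Kato's exotic module $k^{2n}\oplus\Lambda^2k^{2n}$ for $Sp_{2n}$ (see [Ka]). Put $\mathcal N=G\cdot M^+$. This is the unipotent variety if $M=G$, and the nilpotent cone if $M=\mathfrak g$. The *Springer fiber* of $x\in\mathcal N$ is the projective variety
$$\mathcal B_x=\{gB\in\mathcal B:\ g^{-1}x\in M^+\}.$$
Our purpose is to find how many equations are needed to define it near a point.

*1.2.* Spaltenstein proved that the Springer fibers of unipotent elements are equidimensional [Sp1]. Later work on singularities has mostly dealt with one component at a time. Fresse and Melnikov determined the Jordan types in $\mathfrak{sl}_n$ for which all components are smooth [FM]. Perrin and Smirnov showed that the components are normal and Cohen–Macaulay when $x^2=0$ in types $A$ and $D$ [PS].

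One may ask whether the whole fiber is Cohen–Macaulay, or even a local complete intersection. Either property would control how its components meet. However, the variety $\mathcal B_x$ need not be a local complete intersection (see 4.3), and its natural scheme structure need not be Cohen–Macaulay (see 4.4).

For topological consequences it is enough that, near each point, *some* scheme structure is a complete intersection. To our knowledge this has been undecided even for $GL_n(\mathbb C)$. The obvious description of $\mathcal B_x$ in that case uses $N$ equations, which is more than the codimension unless $x$ is regular.

*1.3.* We answer the question in all the cases of 1.1.

**Theorem.** *Let $x\in\mathcal N$. The orbit $G\cdot x$ has even dimension $2m$, and $\mathcal B_x$ has pure codimension $m$ in $\mathcal B$. Every point of $\mathcal B_x$ has an open neighborhood in $\mathcal B$ in which $\mathcal B_x$ is the zero set of $m$ regular functions.*

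The equations are made explicit for $\mathfrak{gl}_n$ in 3.5. The theorem has the following consequences.

**Corollary.** *Let $d=\dim\mathcal B_x$. Let $\Lambda$ be $\mathbb Z/\ell$ or $\mathbb Q_\ell$, for a prime $\ell$ invertible in $k$.*

*(a) If two components of $\mathcal B_x$ contain a point $b$, they are joined by a chain of components containing $b$, in which consecutive terms have an intersection of dimension $d-1$ at $b$.*

*(b) The shifted constant sheaf $\Lambda[d]$ on $\mathcal B_x$ is perverse.*

*(c) Let $H\subset\mathcal B_x$ be a closed subset with affine complement, for instance any hyperplane section. The restriction map $H^i(\mathcal B_x,\Lambda)\to H^i(H,\Lambda)$ is bijective for $i<d-1$ and injective for $i=d-1$.*

*(d) In positive characteristic, $\mathcal B_x$ is Cohen–Macaulay at every point whose local ring is Frobenius split.*

*1.4.* We do not assume that $\mathcal N$ has finitely many orbits. This comes out of the proof. For $w\in W$, choose a representative $\dot w\in G$ and put $M_w=M^+\cap\dot wM^+$.

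**Theorem.** *Every $G$-orbit in $\mathcal N$ is dense in $\overline{G\cdot M_w}$ for some $w\in W$. In particular there are at most $\#W$ orbits. The stabilizer $G_x$ of any $x\in\mathcal N$ satisfies*
$$\dim G_x=\dim T+2\dim\mathcal B_x .$$

For the standard examples these conclusions are known, and our contribution is the uniform proof. Finiteness is due to Richardson in good characteristic [Ri]. Lusztig obtained it for unipotent classes in all characteristics, using the characters of finite reductive groups [Lu]. For the dimension formula in the group case, see [St] and [Sp2].

For $\mathfrak g$ in bad characteristic, finiteness was established type by type, the last cases by the computer calculations of Holt and Spaltenstein [HS] (see [Ja, §2] for an account). For $\mathfrak g^*$ see [Xu]. We know of no earlier proof for $\mathfrak g$ or $\mathfrak g^*$ that covers bad characteristic without such an analysis.

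*1.5.* The proof compares two estimates for the intersection of $M^+$ with an orbit closure $X$. The upper bound on its dimension, together with the description of the equality case, is Steinberg's argument with the variety of triples [St]. We reproduce it in 3.2.

The equations come from a one-parameter subgroup for which $X\cap M^+$ is the attracting set of $o$. We show that a system of parameters on the repelling set cuts out the attracting set near $o$. The resulting dimension inequality is a singular analogue of the equality in the Białynicki-Birula decomposition [BB]. Its proof rests on a standard fact of invariant theory, in the form of Lemma 2.2: a nonempty projective quotient of an irreducible affine variety maps onto the affine quotient (compare [Th]).

*1.6.* Part 2 concerns actions of $\mathbb G_m$ and does not involve $G$. Part 3 proves the two theorems. Part 4 proves the corollary and gives three examples showing the limits of the result.

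Varieties are reduced and may be reducible. A lemma or proposition is referred to by the number of its paragraph.

## 2. Equations of an attracting set

*2.1.* Let $X$ be an affine variety on which $\mathbb G_m$ acts with exactly one fixed point $o$. The algebra $A=k[X]$ is $\mathbb Z$-graded, where $f\in A_i$ means that $f(t\cdot x)=t^if(x)$. Put
$$X^+=\{x\in X:\lim_{t\to0}t\cdot x\text{ exists}\},\qquad X^-=\{x\in X:\lim_{t\to\infty}t\cdot x\text{ exists}\}.$$
Thus $X^+$ is the zero set of the homogeneous functions of negative degree, and $X^-$ is the zero set of those of positive degree. Any such limit is a fixed point, hence equals $o$. Also $X^+\cap X^-=\{o\}$.

*2.2.* The main point is the following.

**Lemma.** *Let $Y\subset X$ be closed, irreducible and $\mathbb G_m$-stable. If $Y\cap X^-=\{o\}$, then $Y\subset X^+$.*

*Proof.* The algebra $R=k[Y]$ is a graded domain. Let $\mathfrak m\subset R_0$ be the ideal of functions of degree zero that vanish at $o$.

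Take $y\in Y\setminus X^+$. Then $y\ne o$, so $y\notin X^-$. Hence there are $f\in R_{-i}$ and $g\in R_j$, with $i,j>0$, that do not vanish at $y$. The function $f^jg^i$ lies in $\mathfrak m$ and is nonzero at $y$. This shows that the zero set of $\mathfrak mR$ is contained in $X^+$. By the Nullstellensatz, every homogeneous element of negative degree is nilpotent in $R/\mathfrak mR$.

Choose finitely many homogeneous generators of $R$. A monomial of sufficiently negative degree contains a high power of some generator of negative degree, and so lies in $\mathfrak mR$. Therefore
$$R_i=\mathfrak mR_i\qquad\text{for all }i\ll0 .$$

The ideal $RR_i$ is generated by finitely many elements of $R_i$, and these elements generate $R_i$ as an $R_0$-module. By Nakayama's lemma, for $i\ll0$ the module $R_i$ is killed by an element of $1+\mathfrak m$. Since $R$ is a domain, $R_i=0$.

A homogeneous element of negative degree thus has a vanishing power, so it is zero. This means that $Y\subset X^+$. ∎

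*2.3.* We apply the lemma to the components of a suitable zero set.

**Proposition.** *Let $m=\dim X^-$. There are homogeneous functions $f_1,\dots,f_m\in A$ such that $X^+$ is an open and closed subset of their zero set.*

*Proof.* Choose homogeneous functions $g_1,\dots,g_s$ of negative degree whose zero set is $X^+$. After replacing them by powers, we may suppose that they have the same degree. Let $E$ be their linear span. The only common zero of $E$ on $X^-$ is $o$.

We choose $f_1,\dots,f_m\in E$ one after another. We require that $f_i$ does not vanish identically on any component of positive dimension of
$$X^-\cap\{f_1=\dots=f_{i-1}=0\}.$$
This excludes finitely many proper subspaces of $E$, so it is possible. Let $V\subset X$ be the zero set of $f_1,\dots,f_m$. It is $\mathbb G_m$-stable and contains $X^+$. The set $V\cap X^-$ is finite and $\mathbb G_m$-stable, so it equals $\{o\}$.

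Every irreducible component $Y$ of $V$ is $\mathbb G_m$-stable. If $o\in Y$, then $Y\subset X^+$ by Lemma 2.2. If $o\notin Y$, then $Y$ is disjoint from $X^+$, because the orbit of any point of $X^+$ has $o$ in its closure. Hence $V\setminus X^+$ is the union of the components that miss $o$, and is closed. ∎

## 3. Orbit closures and Springer fibers

*3.1.* We return to the setting of 1.1. Fix a cocharacter $\gamma$ of $T$ with $\langle\alpha,\gamma\rangle>0$ for all $\alpha\in\Phi^+$, and let $\mathbb G_m$ act through $\gamma$. Let $w_0$ be the longest element of $W$, and put $M^-=\dot w_0M^+$. In both cases (i) and (ii) we have
$$M^+=\{x\in M:\lim_{t\to0}\gamma(t)x=o\},\qquad M^-=\{x\in M:\lim_{t\to\infty}\gamma(t)x=o\}.$$
For $b\in B$, the element $\gamma(t)b\gamma(t)^{-1}$ has a limit as $t\to0$. It follows that $M^+$ is $B$-stable. Since $\mathcal B$ is projective, $G\cdot Y$ is closed for every closed $B$-stable subset $Y\subset M^+$. In particular $\mathcal N$ is closed.

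As a $T$-variety, $\dot wM^+$ is a product of affine lines indexed by $w\Phi^+$. These are root subgroups in case (i) and weight spaces in case (ii). Likewise $M_w$ is the product of the lines indexed by $\Phi^+\cap w\Phi^+$. So $M_w$ is irreducible of dimension $N-l(w)$, where $l$ is the length function.

**Lemma.** *Let $X\subset\mathcal N$ be nonempty, closed and $G$-stable. Then $o$ belongs to $X$ and is its only $\mathbb G_m$-fixed point. Moreover $X^\pm=X\cap M^\pm$, and $\dim X^+=\dim X^-$.*

*Proof.* The set $X$ meets $M^+$, so it contains the limit $o$.

Let $x\in X$ be fixed. Then $\mathcal B_x$ is nonempty, projective and $\mathbb G_m$-stable, so it contains a fixed point. As $\gamma$ is regular, this point is $\dot wB$ for some $w$. Thus $x\in\dot wM^+$. The group $\mathbb G_m$ acts with nonzero weight on each of the lines composing $\dot wM^+$, so $x=o$.

The equalities $X^\pm=X\cap M^\pm$ now follow from 2.1, and they give $X^-=\dot w_0X^+$. ∎

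*3.2.* We next recall Steinberg's argument. Consider
$$Z=\{(x,b,b')\in\mathcal N\times\mathcal B\times\mathcal B:\ b,b'\in\mathcal B_x\}.$$
Let $Z_w$ be the part of $Z$ lying over the $G$-orbit of $(B,\dot wB)$. That orbit has dimension $N+l(w)$, and the fibers of $Z_w$ over it are translates of $M_w$. Hence $\dim Z_w=2N$. Also $Z_w$ is irreducible, being the image of $G\times M_w$, and its projection to $\mathcal N$ is $G\cdot M_w$. By the Bruhat decomposition, $Z$ is the union of the $Z_w$.

**Proposition.** *Let $Y\subset M^+$ be closed, irreducible and $B$-stable. Then $2\dim Y\le\dim G\cdot Y$. If equality holds, then $G\cdot Y=\overline{G\cdot M_w}$ for some $w\in W$.*

*Proof.* Write $S=G\cdot Y$. The variety
$$\widetilde Y=\{(x,gB)\in\mathcal N\times\mathcal B:\ g^{-1}x\in Y\}$$
is irreducible of dimension $N+\dim Y$ and maps onto $S$. Every fiber of this map has dimension at least $e=N+\dim Y-\dim S$.

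The fiber product $P=\widetilde Y\times_S\widetilde Y$ is a closed subset of $Z$, and its fibers over $S$ have dimension at least $2e$. By considering a general point of $S$, we find an irreducible component $P_0$ of $P$ that dominates $S$ and satisfies
$$\dim P_0\ \ge\ \dim S+2e\ =\ 2N+2\dim Y-\dim S .$$
As $\dim Z=2N$, we get $2\dim Y\le\dim S$.

If equality holds, then $\dim P_0=2N$, so $P_0=\overline{Z_w}$ for some $w$. Projecting to $\mathcal N$ gives $S=\overline{G\cdot M_w}$. ∎

*3.3.* We combine the two estimates.

**Proposition.** *Let $X\subset\mathcal N$ be closed, irreducible and $G$-stable, and let $m=\dim(X\cap M^+)$.*

*(a) There are $f_1,\dots,f_m\in k[X]$ such that $X\cap M^+$ is open and closed in their zero set.*

*(b) We have $\dim X=2m$. Every irreducible component $Y$ of $X\cap M^+$ has dimension $m$ and satisfies $G\cdot Y=X$.*

*(c) We have $X=\overline{G\cdot M_w}$ for some $w\in W$.*

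*Proof.* Part (a) follows from Lemma 3.1 and Proposition 2.3.

The components of $X\cap M^+$ are $B$-stable, because $B$ is connected. Applying Proposition 3.2 to one of dimension $m$ gives $2m\le\dim X$.

Now let $Y$ be any component of $X\cap M^+$. By (a), it is a component of the zero set of $m$ functions on the irreducible variety $X$. Krull's theorem yields
$$m\ \ge\ \dim Y\ \ge\ \dim X-m\ \ge\ m .$$
Therefore $\dim Y=m$ and $\dim X=2m$.

By Proposition 3.2, the closed subset $G\cdot Y$ of $X$ has dimension at least $2m$, so it equals $X$. This proves (b). We are then in the equality case of Proposition 3.2, which proves (c). ∎

### Proof of Theorems 1.3 and 1.4

*3.4.* Let $x\in\mathcal N$, and apply Proposition 3.3 to $X=\overline{G\cdot x}$. We obtain $\dim G\cdot x=2m$. Write the zero set of $f_1,\dots,f_m$ as a disjoint union of closed sets $(X\cap M^+)\sqcup C$.

Consider the map
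$$a:G\to X,\qquad g\mapsto g^{-1}x.$$
Its nonempty fibers are cosets of $G_x$, of dimension $\dim G-2m$. Hence $a^{-1}(X\cap M^+)$ has dimension at most $\dim G-m$. This set is the inverse image of $\mathcal B_x$ in $G$, so
$$\dim\mathcal B_x\le N-m .$$

Let $b\in\mathcal B_x$. Choose an open neighborhood $\Omega$ of $b$ on which $G\to\mathcal B$ has a section $\sigma$, for example a translate of the big cell. Put $\varphi=a\circ\sigma$. The set $\Omega'=\Omega\setminus\varphi^{-1}(C)$ is open and contains $b$, and
$$\mathcal B_x\cap\Omega'=\{b'\in\Omega':\ f_1(\varphi(b'))=\dots=f_m(\varphi(b'))=0\}.$$
By Krull's theorem, every component of $\mathcal B_x$ through $b$ has dimension at least $N-m$. So $\mathcal B_x$ has pure codimension $m$, and Theorem 1.3 is proved.

By Proposition 3.3(c), the orbit $G\cdot x$ is dense in some $\overline{G\cdot M_w}$. An orbit is open in its closure, so distinct orbits have distinct closures. There are thus at most $\#W$ orbits. Finally,
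$$\dim G_x=\dim T+2N-2m=\dim T+2\dim\mathcal B_x .$$
This proves Theorem 1.4. ∎

*3.5. Remark.* Since there are finitely many orbits, the successive choices in 2.3 can be made for all orbit closures at once. We obtain one sequence $f_1,\dots,f_N$ of functions on $\mathcal N$ whose first $m$ terms serve for every orbit of dimension $2m$.

For $M=\mathfrak{gl}_n$, take $\gamma(t)=\mathrm{diag}(t^{n-1},\dots,t,1)$. The matrix entry $y_{ij}$ has degree $j-i$, and the entries below the diagonal have zero set $M^+$ on $\mathcal N$. So we may take
$$f_r(y)=\sum_{i>j}c_{r,i,j}\;y_{ij}^{\,(n-1)!/(i-j)},$$
with general constants $c_{r,i,j}$. The local equations of $\mathcal B_x$ are then $f_r(g^{-1}xg)=0$ for $1\le r\le m$, where $g$ runs over a local section of $G\to\mathcal B$.

## 4. Consequences and examples

*4.1.* We first prove parts (a) and (d) of Corollary 1.3. Let $b\in\mathcal B_x$, and let $R$ be the quotient of the regular local ring $\mathcal O_{\mathcal B,b}$ by the $m$ functions of Theorem 1.3. Its dimension is $d=N-m$. So $R$ is a complete intersection, and hence Cohen–Macaulay. Its reduced ring is $\bar R=\mathcal O_{\mathcal B_x,b}$.

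Hartshorne's theorem [Ha] states that the spectrum of a Cohen–Macaulay local ring is connected in codimension one. Applied to $R$, this is (a).

Suppose that $k$ has characteristic $p>0$. For a large power $q$ of $p$, the $q$-th power map of $R$ kills the nilradical. The $q$-th power map of $\bar R$ therefore factors as $\bar R\to R\to\bar R$. The local cohomology of $R$ at the maximal ideal vanishes in degrees $i<d$, so this map induces zero on $H^i_{\mathfrak m}(\bar R)$ for $i<d$. If $\bar R$ is Frobenius split, the induced map is also injective. These groups then vanish, which proves (d). ∎

*4.2.* For parts (b) and (c) we use two consequences of Artin's vanishing theorem [BBD, §4.1].

- If $\iota$ is the inclusion of the zero set of one regular function, then $\iota^*[-1]$ preserves ${}^pD^{\ge0}$.
- If $V$ is affine and $K\in{}^pD^{\ge0}(V)$, then $H^i_c(V,K)=0$ for $i<0$.

On the smooth variety $\Omega'$ of 3.4, the complex $\Lambda[N]$ is perverse. Applying the first statement $m$ times shows that $\Lambda[d]$ lies in ${}^pD^{\ge0}$ on $\mathcal B_x\cap\Omega'$. This condition is local, so it holds on $\mathcal B_x$. The complex also lies in ${}^pD^{\le0}$, since $\dim\mathcal B_x=d$. This proves (b).

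The second statement now gives $H^i_c(\mathcal B_x\setminus H,\Lambda)=0$ for $i<d$. Part (c) follows from the exact sequence
$$H^i_c(\mathcal B_x\setminus H,\Lambda)\to H^i(\mathcal B_x,\Lambda)\to H^i(H,\Lambda)\to H^{i+1}_c(\mathcal B_x\setminus H,\Lambda).\qquad ∎$$

In the examples below, $k=\mathbb C$.

*4.3. Example: the reduced fiber need not be a local complete intersection.* Let $x=e_1\otimes e_4^*\in\mathfrak{gl}_4$, which has Jordan type $(2,1,1)$. The map $g\mapsto(v,\xi)=(g^{-1}e_1,e_4^*g)$ is smooth onto its image. We have $gB\in\mathcal B_x$ exactly when $v_i\xi_j=0$ for all $i\ge j$.

Where $v_1\xi_4\ne0$, these conditions become $\xi_1=v_4=0$ and
$$v_2\xi_2=v_3\xi_2=v_3\xi_3=0 .$$
The three monomials generate a radical ideal of height two, which needs three generators at the origin. So $\mathcal B_x$ is not a local complete intersection. As a set, the same locus is defined by the two equations $v_3\xi_2=0$ and $v_2\xi_2+v_3\xi_3=0$.

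*4.4. Example: the natural scheme structure need not be Cohen–Macaulay.* Identify $\mathfrak{sp}_4$ with $S^2\mathbb C^4$, and order a weight basis of $\mathbb C^4$ by increasing weight. The minimal orbit consists of the squares $v^2$ with $v\ne0$.

Up to smooth maps, the scheme-theoretic fiber of $G\times^BM^+\to\mathfrak{sp}_4$ over such a point is defined by the ideal $(v_iv_j:\ i+j\le5)$ on $\mathbb C^4\setminus\{0\}$. Where $v_4\neq0$, this ideal equals $(v_1,v_2^2,v_2v_3)$. It has the embedded prime $(v_1,v_2,v_3)$, so the scheme is not Cohen–Macaulay.

Our results do not decide whether the reduced variety $\mathcal B_x$ is always Cohen–Macaulay.

*4.5. Example: the theorem fails for partial flags.* Let $x$ be an endomorphism of $V=\mathbb C^6$ of Jordan type $(2,2,2)$, and put $K=\ker x=\operatorname{im}x$. Consider the Spaltenstein variety of flags $V_1\subset V_3\subset V_4$, with $\dim V_i=i$, such that
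$$xV_1=0,\qquad xV_3\subset V_1,\qquad xV_4\subset V_3,\qquad xV\subset V_4 .$$
Then $L=V_1$ and $L'=xV_4$ are lines of $K$, we have $V_4=x^{-1}(L')$, and the remaining condition is
$$L+L'\subset V_3\subset x^{-1}(L\cap L').$$
If $L\ne L'$, then $V_3=K$. If $L=L'$, the choices for $V_3$ form a projective plane.

The variety therefore has two components of dimension four, given by $V_3=K$ and by $L=L'$. Their intersection has dimension two. By the argument of 4.1, the variety is not a set-theoretic complete intersection near any point of this intersection.

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BB] A. Białynicki-Birula, *Some theorems on actions of algebraic groups*, Ann. of Math. 98 (1973).

[FM] L. Fresse, A. Melnikov, *On the singularity of the irreducible components of a Springer fiber in $\mathfrak{sl}_n$*, Selecta Math. 16 (2010).

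[Ha] R. Hartshorne, *Complete intersections and connectedness*, Amer. J. Math. 84 (1962).

[HS] D. F. Holt, N. Spaltenstein, *Nilpotent orbits of exceptional Lie algebras over algebraically closed fields of bad characteristic*, J. Austral. Math. Soc. Ser. A 38 (1985).

[Ja] J. C. Jantzen, *Nilpotent orbits in representation theory*, in: Lie Theory, Progr. Math. 228, Birkhäuser, 2004.

[Ka] S. Kato, *An exotic Deligne–Langlands correspondence for symplectic groups*, Duke Math. J. 148 (2009).

[Lu] G. Lusztig, *On the finiteness of the number of unipotent classes*, Invent. Math. 34 (1976).

[PS] N. Perrin, E. Smirnov, *Springer fiber components in the two columns case for types A and D are normal*, Bull. Soc. Math. France 140 (2012).

[Ri] R. W. Richardson, *Conjugacy classes in Lie algebras and algebraic groups*, Ann. of Math. 86 (1967).

[Sp1] N. Spaltenstein, *On the fixed point set of a unipotent element on the variety of Borel subgroups*, Topology 16 (1977).

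[Sp2] N. Spaltenstein, *Classes unipotentes et sous-groupes de Borel*, Lecture Notes in Math. 946, Springer, 1982.

[St] R. Steinberg, *On the desingularization of the unipotent variety*, Invent. Math. 36 (1976).

[Th] M. Thaddeus, *Geometric invariant theory and flips*, J. Amer. Math. Soc. 9 (1996).

[Xu] T. Xue, *Nilpotent coadjoint orbits in small characteristic*, J. Algebra 397 (2014).
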